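\documentclass[12pt]{amsart}

\usepackage{amsthm, amsfonts, amsmath, amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\ol}[1]{\overline{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ints}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The Oort conjecture, proven by Obus--Wewers and Pop, asserts that cyclic covers of curves over an algebraically closed field of characteristic $p$ lift to characteristic zero. It has remained open whether this holds over other fields $k$, when the lift must be defined over a normal local domain with residue field exactly $k$. We show that the local form of the conjecture holds over every field and that the global form holds over every perfect field. The local lifts are specializations of universal power series, whose coefficients solve a triangular system of polynomial equations. We also show that the global form fails over every imperfect field of characteristic $2$.
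\end{abstract}

\title{The Oort conjecture over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\tableofcontents

\section{Introduction}

We study the following arithmetic form of the lifting problem. Throughout, a \emph{curve} over a field is smooth, projective and geometrically connected.

\begin{problem}[Lifting with fixed residue field]\label{Pmain}
Let $k$ be any field of characteristic $p>0$, and let $G$ be a finite cyclic group.
\begin{enumerate}[\upshape(i)]
\item Let $G$ act faithfully on $k[[t]]$ by $k$-automorphisms. Is this action the reduction of an action on $R[[T]]$, for some normal local domain $R$ of characteristic zero with residue field $k$?
\item Let $G$ act faithfully on a curve $Y$ over $k$. Is $(Y,G)$ the closed fiber of a smooth proper scheme with $G$-action over such a ring $R$?
\end{enumerate}
\end{problem}

When the answer is yes, we say that the action \emph{lifts over $R$}. Normality is required so that an extension of the residue field cannot be hidden by passing to a subring.

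Write $|G|=p^nd$ with $p\nmid d$. For algebraically closed $k$, the two parts of Problem~\ref{Pmain} are equivalent by a local-global principle (\cite{Ga96}, \cite{GM98}, \cite{BM00}), and a positive answer is the \emph{Oort conjecture} (\cite{Oo87}). It was proven by Sekiguchi, Oort and Suwa for $n=1$ (\cite{SOS89}), by Green and Matignon for $n=2$ (\cite{GM98}), and by Obus--Wewers and Pop in general (\cite{OW14}, \cite{Po14}). Recent work, such as Hayashi's preprint \cite{Ha26} on dihedral groups, also takes $k$ to be algebraically closed.

Oort's notes \cite{Oo12} formulate the lifting problem over an arbitrary field, and the case of a residue field that is not algebraically closed is among the open problems in \cite[\S8]{Ob19}. For $n\leq 2$ the known lifts are given by explicit equations. For $n\geq3$, the proof of the Oort conjecture passes to finite extensions of the base ring, so over a finite field $k$ it gives a lift only after enlarging $k$. The distinction matters in other lifting problems: the residue field is a real obstruction to CM liftings of abelian varieties (\cite{CCO14}). \emph{\'Etale} cyclic extensions can be lifted over $\ints_{(p)}[\zeta_{p^n}]$-algebras by Kummer--Artin--Schreier--Witt theory (\cite{SS99}, \cite{DN24}; see also \cite{Sa22}), but that theory does not control ramification.

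Our first theorem answers Problem~\ref{Pmain}(i) for all fields.

\begin{theorem}\label{Tlocal}
Let $k$ be a field of characteristic $p$, and let $G$ be cyclic of order $p^nd$ with $p\nmid d$. Let $R$ be a henselian local $\ints[\zeta_{p^n}]$-algebra with residue field $k$. Then every faithful action of $G$ on $k[[t]]$ by $k$-automorphisms lifts over $R$.
\end{theorem}

For instance, one can take $R=C(k)[\zeta_{p^n}]$, where $C(k)$ is a Cohen ring of $k$. This is a complete DVR with residue field $k$, and it equals $W(k)[\zeta_{p^n}]$ when $k$ is perfect. For algebraically closed $k$, it is the ring suggested in \cite[Remark~1.5]{OW14}.

The answer to Problem~\ref{Pmain}(ii) depends on the field.

\begin{theorem}\label{Tglobal}
Let $k$ be a field of characteristic $p$.
\begin{enumerate}[\upshape(i)]
\item Let a cyclic group of order $p^nd$, with $p\nmid d$, act faithfully on a curve over $k$. Suppose that the residue fields of the ramification points are separable over $k$, as is automatic when $k$ is perfect. Then the action lifts over $C(k)[\zeta_{p^n}]$.
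\item If $p=2$ and $k$ is imperfect, then some curve of genus $6$ over $k$ has an action of $\ints/4$ that lifts over no normal local domain of characteristic zero with residue field $k$.
\end{enumerate}
\end{theorem}

\begin{remark}
Thus the global Oort conjecture holds over all finite fields, is false for arbitrary fields, and holds over a field of characteristic $2$ exactly when that field is perfect. We do not decide which actions with inseparable ramification points lift. In particular, we do not know whether every imperfect field of odd characteristic carries a counterexample.
\end{remark}

\begin{remark}\label{Rinertia}
Over an algebraically closed field it is enough that the inertia groups be cyclic (\cite{Po14}). Over a perfect field, we show that it is enough that they be cyclic and central in the decomposition groups (Theorem~\ref{Tcentral}). Centrality cannot be dropped, even over $\FF_p$ (Proposition~\ref{Pnoncentral}).
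\end{remark}

Theorem~\ref{Tlocal} comes from a parametrization of all automorphisms of order $p^n$. If $\sigma$ is a $k$-automorphism of $k[[t]]$ of order $p^n>1$, its \emph{last jump} is the integer $\ell$ with $\ord(\sigma^{p^{n-1}}t-t)=\ell+1$. It is prime to $p$.

\begin{theorem}\label{Tuniversal}
Let $n,\ell\geq1$ with $p\nmid\ell$, and let $\Omega$ be the polynomial ring over $\ints[\zeta_{p^n},1/\ell]$ in variables $a_j$, for $j\geq1$ with $j\equiv\ell\pmod p$. There is a series $\Sigma\in y\Omega[[y]]$ of order $p^n$ under composition with the following property. For every field $k$ of characteristic $p$, every $k$-automorphism of $k[[y]]$ of order $p^n$ and last jump $\ell$ is conjugate to the image of $\Sigma$ under a homomorphism $\Omega\to k$.
\end{theorem}

Since the $a_j$ satisfy no relations, lifting an automorphism amounts to lifting their values. The construction of $\Sigma$ never locates the branch points of a lift, and this is why it needs no field extension. We instead write down polynomial equations for the \emph{coefficients} of $\Sigma$ and of some auxiliary series. The system is triangular, with the unit $-\ell$ on the diagonal, so it has exactly one solution over any base. In characteristic zero the equations force the order to be $p^n$, and in characteristic $p$ the given automorphism solves them. The proof does not use the results of \cite{OW14} or \cite{Po14}.

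\subsection{Outline of the paper}
In \S\ref{Sidentity} we prove a polynomial identity, Proposition~\ref{Pidentity}, which passes from one layer of a cyclic tower to the layer below it. In \S\ref{Ssystem} we turn this identity into a system of equations. Proposition~\ref{Punique} solves the system, and Proposition~\ref{Porder} shows that the solution has finite order.

In \S\ref{Snormal} we show that every automorphism of order $p^n$ in characteristic $p$ is a solution, and we deduce Theorems~\ref{Tlocal} and~\ref{Tuniversal}. In \S\ref{Scurves} we pass to curves and prove Theorem~\ref{Tglobal}(i). The counterexamples of Theorem~\ref{Tglobal}(ii) and Remark~\ref{Rinertia} are in \S\ref{Scounter}.

\section{The norm identity}\label{Sidentity}

Fix $n\geq1$ and a primitive $p^n$th root of unity $\zeta$. Put $\mc{O}=\ints[\zeta]$, put $\eta_i=\zeta^{p^{n-i}}$ for $0\leq i\leq n$, and put $\lambda=\eta_1-1$. Recall that $\lambda^{p-1}$ divides $p$ in $\mc{O}$.

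\begin{definition}
Let $1\leq i\leq n$ and $q=p^{i-1}$. We write $S_i$ for the polynomial ring over $\mc{O}$ in a variable $Z$ and variables $W_j$, $j\in\ints/q$. We write $s$ for its $\mc{O}$-automorphism
\[
s(Z)=\eta_iZ+W_0,\qquad s(W_j)=W_{j+1}.
\]
\end{definition}

\begin{proposition}\label{Pidentity}
We have $s^{p^i}=1$. Moreover, there is a homogeneous polynomial $P_i\in S_i$ of degree $p$, in which $Z^p$ has coefficient $1$, such that $s(P_1)=P_1$ and, for $i\geq2$,
\begin{equation}\label{Eidentity}
s(P_i)=\eta_{i-1}P_i+\kappa_i\prod_{b=0}^{p-1}W_{bq/p}
\end{equation}
for some $\kappa_i\in\mc{O}$.
\end{proposition}

\begin{proof}
Let $H=\sum_{j=0}^{q-1}\eta_i^{q-1-j}W_j$. Since $\eta_i^q=\eta_1$, we have $s(H)=\eta_iH-\lambda W_0$, and hence
\[
s(H+\lambda Z)=\eta_i(H+\lambda Z).
\]
So $s^{p^i}$ fixes $H+\lambda Z$ and all the $W_j$, and it is therefore the identity. Now put
\[
Q=\frac{(H+\lambda Z)^p-H^p}{\lambda^p}.
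\]
This lies in $S_i$ because $\lambda^{p-1}\mid p$. It is homogeneous of degree $p$, and $Z^p$ has coefficient $1$. For $i=1$ it is fixed by $s$, and we take $P_1=Q$.

Suppose $i\geq2$. Let $\Delta=s-\eta_{i-1}$, and let $M$ be the $\mc{O}$-module of forms of degree $p$ in the $W_j$. The operator $\Delta$ kills $(H+\lambda Z)^p$, so
\begin{equation}\label{Etorsion}
\lambda^p\Delta Q=-\Delta(H^p)\in\Delta M.
\end{equation}
In particular $\Delta Q\in M$.

The automorphism $s$ permutes the monomials of $M$, and $s^q$ fixes them. If a monomial has an orbit of length less than $q$, then it is fixed by $s^{q/p}$. Its exponents are then constant on the cosets of the subgroup of order $p$ in $\ints/q$. As its degree is $p$, it lies in the orbit of $\mu_0=\prod_{b=0}^{p-1}W_{bq/p}$. Choose one monomial $\mu$ from each orbit, with $\mu_0$ among them. Since $s^j\mu\equiv\eta_{i-1}^j\mu\pmod{\Delta M}$, there are $Q_0\in M$ and $c_\mu\in\mc{O}$ with
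\[
\Delta(Q-Q_0)=\sum_\mu c_\mu\mu.
\]

Let $\mu\neq\mu_0$, so that its orbit has length $q$. Since $\eta_{i-1}^q=1$, there is a linear form $M\to\mc{O}$ that sends each $s^j\mu$ to $\eta_{i-1}^j$ and kills all other monomials. This form vanishes on $\Delta M$. By (\ref{Etorsion}) we have $\lambda^p\Delta(Q-Q_0)\in\Delta M$, so $\lambda^pc_\mu=0$ and $c_\mu=0$. We take $P_i=Q-Q_0$ and $\kappa_i=c_{\mu_0}$.
\end{proof}

We fix a choice of the $P_i$ and $\kappa_i$ from now on.

\begin{remark}
The polynomial $Q$ is the homogeneous form of the Kummer--Artin--Schreier polynomial used in \cite{SOS89}, and $H$ is a Lagrange resolvent. For related generic descriptions of unramified cyclic extensions in mixed characteristic, see Saltman \cite{Sa22}.
\end{remark}

\begin{example}\label{Efour}
Let $p=i=2$ and write $\iota=\eta_2$. Then $\lambda=-2$, and we can take
\[
P_2=Z^2-(\iota W_0+W_1)Z,\qquad s(P_2)=-P_2-\iota W_0W_1.
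\]
\end{example}

\section{The system of equations}\label{Ssystem}

Fix $\ell\geq1$ prime to $p$, and let $J=\{j\geq1\mid j\equiv\ell\pmod p\}$. Let $\xi_i$ be the power of $\eta_i$ with $\xi_i^{-\ell}=\eta_i$. Throughout this section, $\Lambda$ is an $\mc{O}[1/\ell]$-algebra and $L_i=\Lambda[[y_i]][1/y_i]$ for $0\leq i\leq n$.

\begin{definition}
A \emph{tower} over $\Lambda$ is a choice of series $u_i,v_i\in1+y_i\Lambda[[y_i]]$ for $1\leq i\leq n$. Given a tower, we embed $L_{i-1}$ in $L_i$ and define a continuous $\Lambda$-automorphism $\sigma_i$ of $L_i$ by
\[
y_{i-1}=y_i^pu_i,\qquad \sigma_i(y_i)=\xi_iy_iv_i.
\]
We let $\sigma_0$ be the identity of $L_0$.
\end{definition}

No relation among the $\sigma_i$ is assumed. For $b\in\ints$ and $0\leq r<p$, the series $y_{i-1}^by_i^r$ has leading term $y_i^{pb+r}$. Subtracting leading terms one at a time shows that $L_i$ is free over $L_{i-1}$ with basis $1,y_i,\ldots,y_i^{p-1}$. Let $N_i\colon L_i\to L_{i-1}$ be the norm.

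Given a tower and a sequence $a=(a_j)_{j\in J}$ in $\Lambda$, put $z_i=y_i^{-\ell}$ and define $w_i\in L_{i-1}$ for $1\leq i\leq n$ by
\begin{equation}\label{Ew}
w_n=\sum_{j\in J}a_jy_{n-1}^{(j-\ell)/p},\qquad
w_{i-1}=\kappa_iN_{i-1}(w_i)\quad(2\leq i\leq n).
\end{equation}

\begin{definition}
The tower is a \emph{solution} for $a$ if, for $1\leq i\leq n$, the following equations hold in $L_i$:
\begin{align}
\sigma_i(z_i)&=\eta_iz_i+w_i,\label{EA}\\
z_{i-1}&=P_i\bigl(z_i;\,w_i,\sigma_{i-1}w_i,\ldots,\sigma_{i-1}^{p^{i-1}-1}w_i\bigr).\label{EB}
\end{align}
\end{definition}

All of these constructions commute with change of the ring $\Lambda$. Let $\Omega=\mc{O}[1/\ell][a_j\mid j\in J]$, graded so that $a_j$ has weight $j$.

\begin{proposition}\label{Punique}
For every $\Lambda$ and every $a\in\Lambda^J$ there is exactly one solution. It is given by
\[
u_i=1+\sum_{e\geq1}U_{i,e}(a)y_i^e,\qquad
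v_i=1+\sum_{e\geq1}V_{i,e}(a)y_i^e,
\]
where $U_{i,e},V_{i,e}\in\Omega$ are homogeneous of weight $ep^{n-i}$ and do not depend on $\Lambda$ or $a$.
\end{proposition}

\begin{proof}
We first write out the equations for the generic tower. Let $\mc{P}$ be the polynomial ring over $\Omega$ in unknowns $u_{i,e}$ and $v_{i,e}$ of weight $ep^{n-i}$, for $1\leq i\leq n$ and $e\geq1$. Take these as the coefficients of $u_i$ and $v_i$. Let $\mathfrak{a}\subset\mc{P}$ be the ideal generated by the $a_j$.

Say that $f=\sum_ef_ey_i^e$ has \emph{weight $m$} if each $f_e$ is homogeneous of weight $m+ep^{n-i}$. Weights add under multiplication. The series $y_i$ has weight $-p^{n-i}$, and $u_i^{\pm1}$ and $v_i^{\pm1}$ have weight $0$. Hence the inclusions $L_{i-1}\subset L_i$ and the maps $\sigma_i$ preserve weights. They also preserve the property of having all coefficients in $\mathfrak{a}$.

Suppose that $f\in L_i$ has weight $m$ and coefficients in $\mathfrak{a}$. Write
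\[
fy_i^r=\sum_{r'=0}^{p-1}f_{r'r}\,y_i^{r'}\qquad(0\leq r<p)
\]
with $f_{r'r}\in L_{i-1}$, by subtracting leading terms. Then $f_{r'r}$ has weight $m+(r'-r)p^{n-i}$ and coefficients in $\mathfrak{a}$. So $N_i(f)=\det(f_{r'r})$ has weight $pm$ and coefficients in $\mathfrak{a}$. Since $w_n$ has weight $\ell$, it follows from (\ref{Ew}) that $w_i$ has weight $\ell p^{n-i}$ and coefficients in $\mathfrak{a}$.

Dividing (\ref{EA}) by $\eta_iz_i$ and (\ref{EB}) by $z_i^p$ gives the equivalent equations
\begin{align*}
v_i^{-\ell}&=1+\eta_i^{-1}y_i^\ell w_i,\\
u_i^{-\ell}&=P_i\bigl(1;\,y_i^\ell w_i,\ y_i^\ell\sigma_{i-1}w_i,\ \ldots\bigr).
\end{align*}
Each right hand side has the form $1+f$, where $f$ has weight $0$ and coefficients in $\mathfrak{a}$. The ideal $\mathfrak{a}$ has no nonzero homogeneous element of weight at most $0$, so $f_e=0$ for $e\leq0$. For $e\geq1$, the coefficient $f_e$ has weight $ep^{n-i}$, and each of its monomials contains some $a_j$. Thus every unknown occurring in $f_e$ has weight \emph{strictly less} than $ep^{n-i}$.

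On the left, the coefficient of $y_i^e$ in $u_i^{-\ell}$ is $-\ell u_{i,e}$ plus a polynomial in the $u_{i,e'}$ with $e'<e$, and likewise for $v_i^{-\ell}$. The system therefore consists of one equation for each unknown. Since $\ell$ is invertible, this equation expresses the unknown as a homogeneous polynomial of the same weight in the $a_j$ and the unknowns of smaller weight. The proposition follows by induction on the weight.
\end{proof}

\begin{proposition}\label{Porder}
For any solution and any $1\leq i\leq n$, the automorphism $\sigma_i$ extends $\sigma_{i-1}$ and satisfies $\sigma_i^{p^i}=1$.
\end{proposition}

\begin{proof}
By Proposition~\ref{Punique}, the assertions are polynomial identities in the $a_j$. So we may take $\Lambda$ to be the fraction field $K$ of $\Omega$. Then $L_i=K((y_i))$ is a totally ramified extension of $L_{i-1}$ of degree $p$. It is generated by $z_i$, because $p\nmid\ell$.

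We use induction on $i$, and put $q=p^{i-1}$. Since $\sigma_{i-1}^q=1$, there is a homomorphism
\[
S_i\to L_{i-1}[X],\qquad Z\mapsto X,\quad W_j\mapsto\sigma_{i-1}^jw_i.
\]
It intertwines $s$ with the automorphism $\tilde{s}$ of $L_{i-1}[X]$ that acts on coefficients by $\sigma_{i-1}$ and sends $X$ to $\eta_iX+w_i$. By Proposition~\ref{Pidentity}, we have $\tilde{s}^{p^i}=1$. Let $\tilde{P}$ be the image of $P_i$ and let $\Pi=\tilde{P}-z_{i-1}$. By (\ref{EB}), $\Pi$ is the minimal polynomial of $z_i$ over $L_{i-1}$.

We claim that $\tilde{s}(\Pi)=\eta_{i-1}\Pi$. This is clear for $i=1$. For $i\geq2$, the induction hypothesis shows that $\sigma_{i-1}^{q/p}$ is trivial on $L_{i-2}$. It is not trivial on $L_{i-1}$, since $\xi_{i-1}^{q/p}\neq1$ in $K$. So it generates $\Gal(L_{i-1}/L_{i-2})$, and the product in (\ref{Eidentity}) maps to $N_{i-1}(w_i)$. By (\ref{Eidentity}) and (\ref{Ew}),
\[
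\tilde{s}(\tilde{P})=\eta_{i-1}\tilde{P}+w_{i-1}.
\]
By (\ref{EA}) at level $i-1$, we also have $\tilde{s}(z_{i-1})=\eta_{i-1}z_{i-1}+w_{i-1}$. Subtracting proves the claim.

It follows that $\tilde{s}$ induces an automorphism $\tilde{\sigma}$ of $L_i=L_{i-1}[X]/(\Pi)$ that extends $\sigma_{i-1}$ and satisfies $\tilde{\sigma}^{p^i}=1$. It is continuous, since the valuation of $L_{i-1}$ extends uniquely to $L_i$. By (\ref{EA}) it agrees with $\sigma_i$ on $z_i=y_i^{-\ell}$. Hence $\tilde{\sigma}(y_i)=\epsilon\sigma_i(y_i)$ for some $\epsilon\in K$ with $\epsilon^\ell=1$. The leading coefficient of $\tilde{\sigma}^{p^i}(y_i)=y_i$ gives $(\epsilon\xi_i)^{p^i}=1$. So $\epsilon^{p^i}=1$, which forces $\epsilon=1$ and $\tilde{\sigma}=\sigma_i$.
\end{proof}

\section{Normal forms in characteristic \texorpdfstring{$p$}{p}}\label{Snormal}

Let $k$ be any field of characteristic $p$. It is an $\mc{O}$-algebra via $\zeta\mapsto1$, so all the $\eta_i$ and $\xi_i$ become $1$.

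We use two standard facts about a $k$-automorphism of $k[[t]]$ of finite order. If its order is a power of $p$, then it sends $t$ into $t+t^2k[[t]]$. If it is an automorphism $\rho$ of order $d$ prime to $p$, then $\rho t\equiv\omega t\pmod{t^2}$ for a primitive $d$th root of unity $\omega\in k$. In that case, replacing $t$ by $d^{-1}\sum_{b=0}^{d-1}\omega^{-b}\rho^bt$ gives $\rho t=\omega t$.

\begin{proposition}\label{Pnormal}
Let $\sigma$ and $\rho$ be commuting $k$-automorphisms of $k[[t]]$ of orders $p^n>1$ and $d$, with $p\nmid d$. Let $\ell$ be the last jump of $\sigma$. Then $p\nmid\ell$, and there are a uniformizer $y_n$ of $k[[t]]$ and a sequence $a\in k^J$ such that:
\begin{enumerate}[\upshape(i)]
\item $\sigma$ is the automorphism $\sigma_n$ of the solution for $a$;
\item $\rho y_n=\omega y_n$ for a primitive $d$th root of unity $\omega$, and $a_j=0$ unless $d\mid j$.
\end{enumerate}
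\end{proposition}

\begin{proof}
We may assume that $\rho t=\omega t$. Let $E=k((t))$, with valuation $\ord$, and let $E_i$ be the fixed field of $\sigma^{p^i}$. Each $E_i$ has residue field $k$, so $E/E_i$ is totally ramified of degree $p^{n-i}$. Put $\tau=\sigma^{p^{n-1}}$. For every $f\in E^\times$ we have
\begin{equation}\label{Eraise}
\ord(\sigma f-f)>\ord(f),
\end{equation}
and the same holds for $\tau$. If $p\nmid\ord(f)$, then $\ord(\tau f-f)=\ord(f)+\ell$.

\emph{The top layer.} By Artin--Schreier theory there is $z\in E$ with $\tau z=z+1$. Any such $z$ has negative order, so we can choose one of maximal order. Averaging over $\langle\rho\rangle$, we may assume that $\rho z=z$. If $p$ divided $\ord(z)$, we could increase the order by subtracting an element of $E_{n-1}$ with the same leading term. So $p\nmid\ord(z)$, and $\tau z-z=1$ gives $\ord(z)=-\ell$. Thus $p\nmid\ell$. Also $d\mid\ell$, since $\rho z=z$.

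Let $z_n$ be the scalar multiple of $z$ with leading term $t^{-\ell}$. Then $z_n=y_n^{-\ell}$ for a unique $y_n\in t+t^2k[[t]]$. The element $w_n=\sigma z_n-z_n$ is fixed by $\tau$, so it lies in $E_{n-1}$.

\emph{The lower layers.} Let $1\leq i\leq n$. Suppose we have found a uniformizer $y_i$ of $E_i$ such that $z_i=y_i^{-\ell}$ is fixed by $\rho$ and $w_i=\sigma z_i-z_i$ lies in $E_{i-1}$. The homomorphism
\[
S_i\to E,\qquad Z\mapsto z_i,\quad W_j\mapsto\sigma^jw_i
\]
intertwines $s$ with $\sigma$. Let $z_{i-1}$ be the image of $P_i$, which is fixed by $\rho$, and put $w_{i-1}=\sigma z_{i-1}-z_{i-1}$. By Proposition~\ref{Pidentity}, this difference is zero if $i=1$, while for $i\geq2$ we have
\begin{equation}\label{Enorm}
w_{i-1}=\kappa_iN_{E_{i-1}/E_{i-2}}(w_i)\in E_{i-2}.
\end{equation}
In the latter case
\[
\sigma^{p^{i-1}}z_{i-1}-z_{i-1}=\sum_{j=0}^{p^{i-1}-1}\sigma^jw_{i-1}=p\sum_{j=0}^{p^{i-2}-1}\sigma^jw_{i-1}=0.
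\]
So $z_{i-1}\in E_{i-1}$ in both cases.

By (\ref{Eraise}) and the shape of $P_i$, we have $z_{i-1}\in z_i^p(1+tk[[t]])$. Hence $z_{i-1}=y_{i-1}^{-\ell}$ for a unique $y_{i-1}\in y_i^p(1+tk[[t]])$. The ratio $\sigma^{p^{i-1}}(y_{i-1})/y_{i-1}$ is an $\ell$th root of unity congruent to $1$ modulo $t$, so it equals $1$. Thus $y_{i-1}$ is a uniformizer of $E_{i-1}$, and the construction continues.

\emph{The solution.} We now have $E_i=k((y_i))$ for all $i$. The series $u_i=y_{i-1}/y_i^p$ and $v_i=\sigma(y_i)/y_i$ form a tower with $\sigma_i=\sigma|_{E_i}$. Since $w_n\in k((y_{n-1}))$ and $\ord(w_n)>-\ell$, we can write $w_n$ as in (\ref{Ew}) for a unique $a\in k^J$. By (\ref{Enorm}), the other $w_i$ also agree with (\ref{Ew}). Equations (\ref{EA}) and (\ref{EB}) hold by construction. This proves (i).

Since $\rho$ fixes $z_i$, the ratio $\rho y_i/y_i$ is an $\ell$th root of unity. It is therefore constant, and equals $\omega^{\ord(y_i)}$. So $\rho y_n=\omega y_n$ and $\rho y_{n-1}=\omega^py_{n-1}$. As $\rho w_n=w_n$, we have $a_j=0$ unless $d\mid j-\ell$. Since $d\mid\ell$, this proves (ii).
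\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tuniversal}]
Put $\Sigma=\xi_ny(1+\sum_{e\geq1}V_{n,e}y^e)$. Its order divides $p^n$ by Proposition~\ref{Porder}, and its leading coefficient has order exactly $p^n$. The specialization property follows from Proposition~\ref{Pnormal} with $\rho=1$ and the uniqueness in Proposition~\ref{Punique}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tlocal}]
Write $G=\langle\sigma\rangle\times\langle\rho\rangle$ with factors of orders $p^n$ and $d$. Since $R$ is henselian, $\omega$ lifts to a $d$th root of unity $\tilde{\omega}\in R$. If $n=0$, then $T\mapsto\tilde{\omega}T$ is a lift.

Otherwise, choose $y_n$ and $a$ as in Proposition~\ref{Pnormal}. The integer $\ell$ is a unit in $R$. Lift each $a_j$ to an element $\tilde{a}_j\in R$, taking $\tilde{a}_j=0$ when $a_j=0$. The solution for $\tilde{a}$ gives an automorphism $\tilde{\sigma}$ of $R[[y_n]]$ with $\tilde{\sigma}^{p^n}=1$. By the uniqueness in Proposition~\ref{Punique}, it reduces to $\sigma$.

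Since $V_{n,e}$ has weight $e$, and $\tilde{a}_j=0$ unless $d\mid j$, we have $V_{n,e}(\tilde{a})=0$ unless $d\mid e$. So $\tilde{\sigma}$ commutes with $y_n\mapsto\tilde{\omega}y_n$, and together these automorphisms lift the action of $G$. Finally $R[[y_n]]=R[[T]]$, where $T\in y_nR[[y_n]]$ is any lift of $t$.
\end{proof}

\begin{example}
Let $k=\FF_2(\theta)$ with $\theta^2+\theta=1$. The elliptic curve $z^2+z=x^3$ has an automorphism $\sigma$ of order $4$ with $\sigma x=x+1$ and $\sigma z=z+x+\theta$. At the origin we have $\ell=3$, $z_2=z$ and $w_2=x+\theta$. By Example~\ref{Efour}, $z_1=z^2+z=x^3$, so $y_1=1/x$. The parameters of $\sigma$ are thus $a_1=1$, $a_3=\theta$, and $a_j=0$ for $j>3$.
\end{example}

\section{From power series to curves}\label{Scurves}

Let a finite group $G$ act faithfully on a curve $Y$ over $k$, and let $X=Y/G$. For a closed point $P\in Y$, the \emph{decomposition group} $D_P$ is the stabilizer of $P$. The \emph{inertia group} $I_P$ is the subgroup of $D_P$ acting trivially on the residue field $k(P)$. We call $P$ a \emph{ramification point} if $I_P\neq1$. The following statement contains Theorem~\ref{Tglobal}(i).

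\begin{theorem}\label{Tcentral}
Suppose that, for every ramification point $P$, the extension $k(P)/k$ is separable and $I_P$ is cyclic, central in $D_P$, and of order not divisible by $p^{n+1}$. Let $R$ be a complete DVR of characteristic zero with residue field $k$ that contains $\zeta_{p^n}$. Then $(Y,G)$ lifts over $R$.
\end{theorem}

Let $\pi$ be a uniformizer of $R$. For a finite separable extension $k'/k$, write $R_{k'}$ for the corresponding unramified extension of $R$. The decomposition group may act nontrivially on $k(P)$, so we first adapt Theorem~\ref{Tlocal} to that situation.

\begin{lemma}\label{Ltwist}
In the setting of Theorem~\ref{Tcentral}, let $P$ be a ramification point with image $x\in X$. There are a power series ring $\mc{A}$ in one variable over $R_{k(x)}$ and a finite free $\mc{A}$-algebra $\mc{B}$ with $D_P$-action whose reduction modulo $\pi$ is the $D_P$-extension $\hat{\mc{O}}_{X,x}\subseteq\hat{\mc{O}}_{Y,P}$.
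\end{lemma}

\begin{proof}
Write $D=D_P$, $I=I_P$ and $k_0=k(x)$. Let $F\subseteq E$ be the fraction fields of the two complete local rings. Since $k_0/k$ is separable, $F$ is a Laurent series field over $k_0$ as a $k$-algebra. We write $\Gamma_F$ and $\Gamma_{k_0}$ for absolute Galois groups.

The projection $\Gamma_F\to\Gamma_{k_0}$ has a continuous section. Indeed, let $F'$ be obtained by adjoining a compatible system of prime-to-$p$ roots of a uniformizer. Then $\Gamma_{F'}\to\Gamma_{k_0}$ is surjective with pro-$p$ kernel. It splits because $\Gamma_{k_0}$ has $p$-cohomological dimension at most $1$ (\cite[I.3.4 and II.2.2]{Se97}).

Let $\chi\colon\Gamma_F\to D$ define $E$. Let $\chi_0\colon\Gamma_F\to D$ be the composite of the projection, the section and $\chi$. Then $\chi_0$ cuts out an unramified extension $Fk_1$, with $k_1/k_0$ finite Galois, and $\chi\equiv\chi_0$ modulo $I$. Because $I$ is central, $\chi_1=\chi\chi_0^{-1}$ is a homomorphism $\Gamma_F\to I$. It agrees with $\chi$ on inertia. Let $E_1/F$ be the $I$-extension it cuts out. Then $E_1k_1=Ek_1$, so the residue field of $E_1$ is separable over $k_0$. As inertia surjects onto $I$, this residue field is $k_0$.

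Thus $E_1=k_0((t))$, and $Ek_1=k_1((t))$ has Galois group $I\times\Gal(k_1/k_0)$ over $F$. By Theorem~\ref{Tlocal}, the action of $I$ lifts to $R_{k_0}[[T]]$. So $I\times\Gal(k_1/k_0)$ acts on $\mc{B}'=R_{k_1}[[T]]$, lifting its action on $k_1[[t]]$. The element $N=\prod_{g\in I}gT$ is invariant and reduces to a uniformizer of $F$. By Weierstrass division, $\mc{B}'$ is finite and free over $\mc{A}=R_{k_0}[[N]]$.

Let $H=\Gal(Ek_1/E)$ and $\mc{B}=(\mc{B}')^H$. The quotient of $I\times\Gal(k_1/k_0)$ by $H$ is $D$, which therefore acts on $\mc{B}$. The group $H$ acts faithfully on $k_1$, so there is $c\in R_{k_1}$ with $\sum_{h\in H}hc=1$. The map $b\mapsto\sum_{h\in H}h(cb)$ is an $\mc{A}$-linear projector from $\mc{B}'$ onto $\mc{B}$. Modulo $\pi$ it is a projector onto $k_1[[t]]^H=\hat{\mc{O}}_{Y,P}$. So $\mc{B}$ is finite and free over $\mc{A}$ and has the required reduction.
\end{proof}

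The rest is the usual patching argument (see \cite[\S3]{Ob19}). We include it because the local-global principle is normally stated for algebraically closed fields.

\begin{proof}[Proof of Theorem~\ref{Tcentral}]
The quotient $X$ is a curve, so it lifts to a smooth projective $R$-scheme $\mc{X}$ (\cite[III, \S7]{SGA1}). For each branch point $x$, choose $P$ above it and take $\mc{A}$ and $\mc{B}$ as in Lemma~\ref{Ltwist}. The ring $\hat{\mc{O}}_{\mc{X},x}$ is also a power series ring over $R_{k(x)}$, so we can identify it with $\mc{A}$ compatibly with reduction. Let $\mc{C}_x$ be the algebra with $G$-action induced from $\mc{B}$. It is finite and free over $\hat{\mc{O}}_{\mc{X},x}$, and it lifts the completion of $Y$ above $x$.

Let $X_m=\mc{X}\otimes R/\pi^m$, and let $U_m\subseteq X_m$ be the complement of the branch points. Over $U_1$ the cover $Y\to X$ is a $G$-torsor, and this torsor lifts uniquely to $U_m$ (\cite[I, \S8]{SGA1}). Over the punctured spectrum of $\hat{\mc{O}}_{X_m,x}$, the algebra $\mc{C}_x/\pi^m$ is flat with \'etale reduction, so it is \'etale. By the same uniqueness, it is canonically isomorphic there to the pullback of the lifted torsor.

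Formal gluing (\cite[Tag 05E5]{Stacks}) now gives finite locally free $\mc{O}_{X_m}$-algebras with $G$-action, compatible as $m$ varies. By Grothendieck's existence theorem (\cite[5.1.4]{EGA3}), they come from a finite flat morphism $\mc{Y}\to\mc{X}$ with $G$-action and closed fiber $Y\to X$. The scheme $\mc{Y}$ is proper and flat over $R$ with smooth closed fiber, so it is smooth.
\end{proof}

\section{Counterexamples}\label{Scounter}

In this section $R$ is a normal local domain of characteristic zero, with residue field $k$ and fraction field $K$. Its henselization has the same properties. So, to show that an action does not lift, we may and do assume that $R$ is henselian.

\begin{lemma}\label{Lfixed}
Let $\sigma\neq1$ be an automorphism of finite order of a curve $Y$ over $k$, and suppose that $(Y,\langle\sigma\rangle)$ has a lift $\mc{Y}$ over $R$. There is a specialization map $\mc{Y}^\sigma(\ol{K})\to Y^\sigma(\ol{k})$, equivariant for a surjection $\Gal(\ol{K}/K)\to\Aut(\ol{k}/k)$. The number of points specializing to a given point is the length of the fixed scheme $Y^\sigma_{\ol{k}}$ there. A $K$-rational fixed point specializes to a $k$-rational point.
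\end{lemma}

\begin{proof}
The fixed scheme $\mc{Y}^\sigma$ is a pullback of the diagonal, so it is locally defined by one equation. It is proper with finite closed fiber, hence finite over $R$. It is therefore a relative effective Cartier divisor, and so it is finite and free over $R$. Its generic fiber is \'etale, since $K$ has characteristic zero.

The integral closure $\ol{R}$ of $R$ in $\ol{K}$ is a henselian local ring with residue field $\ol{k}$. Over $\ol{R}$, the fixed scheme is a disjoint union of finite free local schemes indexed by $Y^\sigma(\ol{k})$. This gives the specialization map and the count. Since $R$ is normal, $\Gal(\ol{K}/K)$ surjects onto $\Aut(\ol{k}/k)$, and every $K$-point of a finite $R$-scheme extends to an $R$-point.
\end{proof}

The \emph{multiplier} of a point of $\mc{Y}^\sigma(\ol{K})$ is the eigenvalue of $\sigma$ on its tangent line. It is a root of unity of the same order as $\sigma$, and it is compatible with the action of $\Gal(\ol{K}/K)$.

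\subsection{Imperfect fields}
Let $k$ have characteristic $2$, and let $c\in k$ be a non-square. Let $Y$ be the regular projective model of
\[
y^2+y=x^3,\qquad z^2+z=x^3y+cx^5,
\]
and let $\sigma(x,y,z)=(x,\,y+1,\,z+y)$. Then $\sigma^2$ fixes $x$ and $y$ and sends $z$ to $z+1$, so $\sigma$ has order $4$. The next proposition proves Theorem~\ref{Tglobal}(ii).

\begin{proposition}\label{Pimperfect}
The curve $Y$ is smooth and geometrically connected of genus $6$, and $(Y,\langle\sigma\rangle)$ does not lift over $R$.
\end{proposition}

\begin{proof}
Let $C$ be the elliptic curve $y^2+y=x^3$. The double cover $Y\to C$ is \'etale away from the origin $O$. At $O$, the function $u=x/y$ is a uniformizer, and
\[
\epsilon=x^3/y^2=1+1/y\equiv1\pmod{u^3}.
\]
In terms of $Z=u^5z$, the equation of the cover becomes
\[
Z^2+u^5Z=u\epsilon^4+c\epsilon^5.
\]
The right hand side is congruent to $c+u$ modulo $u^2$. So this equation is smooth over $k$ along $u=0$, and it describes $Y$ there. The fiber over $O$ is a single point $P$, with residue field $k(\sqrt{c})$. There is only one geometric point above $O$, so $Y$ is geometrically connected.

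Over $\ol{k}$, the function $Z-\sqrt{c}$ is a uniformizer at $P$, and $u$ has order $2$. We have
\[
\sigma^2Z-Z=u^5,\qquad
\sigma Z-Z=\epsilon^{-5}(Z+u^2\epsilon)-Z\equiv u^2\pmod{u^3}.
\]
So the fixed schemes of $\sigma$ and $\sigma^2$ are supported at $P$ and have lengths $4$ and $10$. The Riemann--Hurwitz formula for $Y\to C$ shows that $Y$ has genus $6$.

Suppose that $\mc{Y}$ is a lift. By Lemma~\ref{Lfixed}, $\sigma$ has $4$ fixed points on $\mc{Y}_{\ol{K}}$ and $\sigma^2$ has $10$. The quotient map by $\langle\sigma\rangle$ thus has $4$ branch points of index $4$ and $3$ of index $2$. Fix a square root $\iota$ of $-1$ in $\ol{K}$, and let $\nu$ be the number of fixed points of $\sigma$ with multiplier $-\iota$. In an abelian cover of a proper curve in characteristic zero, the canonical generators of inertia over the branch points have product $1$. Hence
\[
(4-\nu)-\nu+3\cdot2\equiv0\pmod4,
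\]
and $\nu$ is odd.

Therefore exactly one of the four fixed points has a multiplier different from that of the other three. This point is fixed by $\Gal(\ol{K}/K)$, so it is $K$-rational. By Lemma~\ref{Lfixed}, $P$ is then $k$-rational, a contradiction.
\end{proof}

\subsection{Non-central inertia}
Let $p\geq5$ and $k=\FF_p$. Let $Y$ be the curve
\[
z^p-z=\frac{x}{(x^{p-1}-1)(x^{p-1}-2)},
\]
and let $G=\FF_p\rtimes\FF_p^\times$ act by $(x,z)\mapsto(\alpha x,\alpha z+\beta)$.

\begin{proposition}\label{Pnoncentral}
All inertia groups of this action are cyclic, but $(Y,G)$ does not lift over $R$.
\end{proposition}

\begin{proof}
Let $\sigma(x,z)=(x,z+1)$ and $\rho(x,z)=(2x,2z)$, so that $\rho\sigma\rho^{-1}=\sigma^2$. The right hand side of the equation has only simple poles, none of them at $0$ or $\infty$. Above each pole $b\in\ol{\FF}_p$ there is a single point $P_b$, with uniformizer $1/z$ and inertia group $\langle\sigma\rangle$. The fixed scheme of $\sigma$ has length $2$ there. Every other inertia group meets $\langle\sigma\rangle$ trivially, so it embeds in $\FF_p^\times$ and is cyclic.

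Suppose that there is a lift. Let $M_b$ be the multiset of multipliers of the two fixed points of $\sigma$ that specialize to $P_b$. These are primitive $p$th roots of unity. For $e\in\FF_p^\times$, write $M_b^e$ for the multiset of their $e$th powers. Since $M_b$ has two elements, $M_b^e=M_b$ implies $e^2=1$.

Choose an element of $\Gal(\ol{K}/K)$ that induces Frobenius on $\ol{\FF}_p$, and say that it raises $p$th roots of unity to the power $e$. Then $M_{b^p}=M_b^e$ for every pole $b$. Taking $b=1$ gives $e^2=1$. Now take $b$ with $b^{p-1}=2$, so that $b^p=2b$. The relation $\rho\sigma\rho^{-1}=\sigma^2$ gives $M_b=M_{2b}^2$, and hence $M_b=M_b^{2e}$. So $4=(2e)^2=1$ in $\FF_p$, which is false for $p\geq5$.
\end{proof}

\end{document}
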